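\documentclass[letterpaper,11pt]{scrartcl}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Superlogarithmic lower bound for randomized \\ navigation among rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the wall problem, in which a robot must reach a line at distance $n$
in a plane containing unknown axis-parallel rectangular obstacles. Its
deterministic competitive ratio is $\Theta(\sqrt n)$ (Papadimitriou and
Yannakakis 1989; Blum et al.\ 1991). Randomization reduces the ratio to
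$O(n^{4/9}\log n)$ (Berman et al.\ 1996), and it has been a long-standing
question how much further it can go. The known lower bound for randomized
robots is only $\Omega(\log\log n)$ (Karloff et al.\ 1991).

We improve this bound exponentially, to
$\Omega(\log^{5/2}n/(\log\log n)^8)$. In particular, no robot is
$O(\log n)$-competitive, or even $O(\log^2 n)$-competitive. The proof nests a
hard instance for bandits with switching costs over many scales. It applies to
robots with vision, and also when the target is a point.
\end{abstract}

\section{Introduction}

Navigation in an unknown scene is one of the earliest geometric problems in
competitive analysis. It was introduced by Papadimitriou and
Yannakakis~\cite{PY91}. In the \emph{wall problem}, a point robot starts at the
origin of the plane and has to reach the line $x=n$. The plane contains
disjoint open axis-parallel rectangles, called obstacles, whose sides have
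length at least $1$. The robot cannot enter an obstacle, but it can move along
its boundary, even where two obstacles touch. It knows its own position, and it
discovers obstacles only as it travels. The length of its route is compared to
the length of a shortest route in the same scene.

\subsection{From Deterministic to Randomized Robots}

Deterministic robots are well understood. Papadimitriou and
Yannakakis~\cite{PY91} proved a lower bound of $\Omega(\sqrt n)$ on their
competitive ratio. Blum, Raghavan and Schieber~\cite{BRS97} matched it, both for
the wall problem and for a point target at distance $n$. Tight bounds are also
known for reaching the center of a square room~\cite{BBFY94} and for making
repeated trips through the same scene~\cite{BC00}.

The picture for randomized robots is far less complete. Berman et
al.~\cite{BBFKRS96} broke the deterministic barrier with an
$O(n^{4/9}\log n)$-competitive algorithm. In the other direction, Karloff,
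Rabani and Ravid~\cite{KRR94} showed that the ratio is not constant, by proving
a lower bound of $\Omega(\log\log n)$ for scenes with $n$ obstacles. We are not
aware of a published improvement of either bound.

\subsection{Task Systems and Local Information}

A natural source of hard scenes is the theory of metrical task
systems~\cite{BLS92}. The height of the robot plays the role of the state, and a
column of obstacles plays the role of a task. This approach has a limit. Every
task system with $n^{O(1)}$ states admits an $O(\log^2 n)$-competitive
randomized algorithm~\cite{BCLL21}, so encoding such a system cannot give a
larger bound. Bubeck, Coester and Rabani~\cite{BCR23} showed that $\log^2 n$ is
attained, using metrics that resemble diamond graphs.

However, an algorithm for a task system sees the entire task, whereas a robot
sees only its surroundings. In online learning, this is the difference between
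full feedback and bandit feedback. When switching between actions is costly, it
raises the regret over $T$ rounds from $\Theta(\sqrt T)$ to
$\widetilde\Theta(T^{2/3})$, as shown by Dekel et al.~\cite{DDKP14} following
Cesa-Bianchi et al.~\cite{CDS13}. Their bound does not transfer directly to
navigation. It concerns an additive loss, while we need a large multiplicative
one. Moreover, a robot can walk back and inspect the route that it did not
take.

\subsection{Our Results}

We show that local information pushes the ratio beyond what task systems can
give.

\begin{theorem}\label{thm:main}
Every randomized algorithm for the wall problem has competitive ratio
\[
\Omega\left(\frac{\log^{5/2} n}{(\log\log n)^{8}}\right).
\]
This holds against an oblivious adversary, and even if the robot has vision.
\end{theorem}

The scenes that we construct are small, and they have short routes that end at
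height $0$. This gives the same bound in two other standard formulations.

\begin{corollary}\label{cor:point}
The bound of Theorem~\ref{thm:main} also holds when the target is a point at
distance $n$. For both kinds of target, it holds for scenes with at most $n$
obstacles.
\end{corollary}

These results do not determine the randomized competitive ratio, as we prove no
new upper bound.

The construction is recursive. An instance of level $j$ offers two lanes, each
filled with instances of level $j-1$. One lane contains fewer of them, by a
fraction of order $\eps$. The robot cannot profit from this discount, as long as
crossing the instance costs at most about $\eps^{-3}$ times as much as changing
lanes. The offline route collects the discount at every level, and over roughly
$1/\eps$ levels the discounts compound. What remains is its vertical travel
towards the better lanes, which is an $\eps^3$ fraction of the robot's cost per
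level. We spread this travel out as a slope. The slopes of different levels have
random signs, so $1/\eps$ of them add up to only $\eps^{-1/2}$ times a single
one. Up to logarithmic factors, the resulting ratio is $\eps^{-5/2}$, with
$1/\eps\approx\log n$.

Several ingredients come from earlier work. Nesting a one-level lower bound so
that a small advantage accumulates across scales is a technique used for server
problems in~\cite{BBCJ20,BCR23}. From~\cite{BCR23} we take the layout of two
routes that separate, compete and rejoin, and the device of letting the
algorithm quit for a price. We hide the better lane behind clipped multi-scale
Gaussian noise, as in~\cite{DDKP14}. Variants of that argument have been given
for learners with extra observations~\cite{CZJ23} and for noise that restarts in
blocks~\cite{Gan26}. Cancellation between slopes at different scales goes back
to Ajtai, Koml\'os and Tusn\'ady~\cite{AKT84}. Our proof is self-contained,
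apart from standard facts of probability.

\subsection{Preliminaries}

A randomized robot is \emph{$\rho$-competitive} if, in every scene, the expected
length of its route is at most $\rho$ times the length of a shortest route. A
point is \emph{visible} if the segment joining it to the robot meets no
obstacle. We let the robot learn an entire obstacle as soon as one point of its
boundary is visible. This is at least as much as it would learn by touch or by
ordinary vision.

Most of the proof takes place in a discrete model. A \emph{field} of length
$\ell$ is a function $F\colon\{1,\dots,\ell\}\times\Z\to[0,\infty]$. It defines
a graph on the nodes $(x,y)$ with $x\in\{0,\dots,\ell\}$ and $y\in\Z$. The nodes
with a given $x$ form \emph{line} $x$, and those with a given $y$ form
\emph{row} $y$. A vertical step between $(x,y)$ and $(x,y+1)$ costs $1$. A
horizontal step between $(x-1,y)$ and $(x,y)$, in either direction, costs the
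\emph{toll} $F(x,y)$.

A \emph{walker} starts on line $0$ or line $\ell$, called its \emph{entry line},
and has to reach the other one. It sees the tolls of the edges incident to its
current node. We give it two advantages. First, vertical steps on the entry line
are free. Second, it may \emph{quit} at any time by paying a given price. We
consider only walkers that finish or quit almost surely.

A random field is \emph{$v$-hard} if every walker, entering from either end with
quitting price $2v$, has expected cost at least $v$. It makes no difference
whether the walker is allowed to randomize. A $v$-hard field is also $v'$-hard
for $v'<v$, because lowering the price to $2v'$ leaves the walker with at least
a $v'/v$ fraction of its cost.

\section{Proof of the lower bound}

Let $b$ be a sufficiently large integer. All estimates below hold once $b$
exceeds an absolute constant. Set
\begin{gather*}
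B=2^b,\qquad \eps=\frac1{bB},\qquad Q=\lceil\eps^{-1/2}\rceil,\\
T=2^{-18}B^3,\qquad m=B^3,\qquad N=2Tm,\qquad c_0=T/64,
\end{gather*}
and let $f(q)=108\,Q+q^2/Q$. The following lemma is the core of the argument.
We call its parameter $q$ the \emph{tilt}.

\begin{lemma}\label{lem:main}
For all integers $j\ge0$ and $q\in[-Q,Q]$ there is a random field $G_j(q)$ of
length $\ell_j=(3N/2)^j$. It has finitely many outcomes, each with tolls in
$\{0,c_0,\infty\}$ and with vertical period $N^j$, and it has two properties:
\begin{enumerate}
\item[(a)] $G_j(q)$ is $c_0N^j$-hard.
\item[(b)] Every outcome contains a walk from $(0,0)$ to $(\ell_j,qN^j)$ that
never steps left and stays in the rows $|y|\le(Q+1)N^j$. The expected sum of its
tolls is at most $(1-\eps/4)^j c_0N^j$, and its expected number of vertical
steps is at most $f(q)N^j$.
\end{enumerate}
\end{lemma}

We first prepare three tools for Property~(a). We then prove
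Lemma~\ref{lem:main}, and finally turn its fields into scenes.

\subsection{Three Tools}

\begin{lemma}\label{lem:concat}
If $F_1,\dots,F_k$ are independent and $F_i$ is $v_i$-hard, then their
concatenation is $(v_1+\dots+v_k)$-hard.
\end{lemma}

\begin{proof}
By symmetry, suppose that the walker enters from the left. Phase $i$ begins when
it first reaches the left line of $F_i$, and ends when it first reaches the
right line. Let $X_i$ be the cost of its steps in phase $i$ that use an edge of
$F_i$ not lying on the left line. Whether phase $i$ begins does not depend on
$F_i$.

Fix the other fields. We obtain a walker for $F_i$ by copying phase $i$, waiting
on the entry line whenever the original walker is further to the left. Hence
\[
\E\big[X_i+2v_i\cdot\one[\text{quit in phase }i]\big]\ \ge\
v_i\cdot\Pr[\text{phase $i$ begins}].
\]
A walker that quits in phase $i$ pays at least $2v_i+\sum_{i'>i}v_{i'}$. Summing
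over $i$ proves the claim.
\end{proof}

The second tool deals with a walker that chooses between two lanes and may go
back. A \emph{corridor} is a field divided into \emph{segments} $1,\dots,\tau$
by lines $0=x_0<x_1<\dots<x_\tau$, which we call \emph{gates}. A \emph{cell} is
a pair $(t,a)$ of a segment $t$ and a \emph{side} $a\in\{-1,+1\}$. Each cell has
a fixed set of rows $L_{t,a}$, its \emph{lane}, and a random field $F_{t,a}$ of
length $x_t-x_{t-1}$. In segment $t$, the corridor agrees with $F_{t,a}$ on the
rows of $L_{t,a}$. All its other tolls are infinite.

\begin{lemma}\label{lem:corridor}
Consider a corridor whose fields $F_{t,a}$ are independent and $v_{t,a}$-hard,
with $v_{t,a}\le v^*$. Suppose that $L_{t,+1}$ and $L_{t',-1}$ are at distance
at least $16v^*$ whenever $|t-t'|\le1$. For any walker with quitting price at
least $\tau v^*$, one can grow a set $A$ of cells, one cell at a time and by a
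rule that depends only on the walk and the lanes, so that:
\begin{enumerate}
\item[(i)] The next cell to be added is determined by the fields of the cells
added so far.
\item[(ii)] In the end, every gate has a side $a$ such that $(t,a)\in A$ for
each segment $t$ adjacent to that gate.
\item[(iii)] The expected cost of the walker is at least
$\E\big[\sum_{(t,a)\in A}v_{t,a}\big]-8v^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the walker is deterministic and never pays an infinite toll.
A node $(x,y)$ is an \emph{$a$-node} if $y\in L_{t,a}$ for some $t$ with
$x_{t-1}\le x\le x_t$. No node belongs to both sides. A \emph{switch} is a part
of the walk that leads from an $a$-node to a $(-a)$-node and visits no node of
either side in between. Every horizontal step joins two nodes of the same side,
so a switch is vertical and has length at least $16v^*$. We ignore switches on
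the entry line. Let $S$ be the number of the remaining ones.

We \emph{mark} gates for sides as follows.
\begin{itemize}
\item Initially, the entry line is marked for both sides.
\item When the walker visits an $a$-node on a gate, that gate is marked for $a$.
\item When it completes a switch on line $x$, we take the first segment $t$ with
$x_{t-1}\le x\le x_t$ and mark both of its gates for both sides.
\item If it quits, every gate that has no mark is marked for $+1$.
\end{itemize}
Cell $(t,a)$ joins $A$ as soon as one of its gates is marked for $a$, with ties
broken in a fixed order. Every gate is eventually marked, which gives~(ii). To
see a toll of $F_{t,a}$, the walker must either visit an $a$-node on a gate of
segment $t$ or complete a switch strictly inside that segment. In both cases the
cell is already in $A$ when the toll is seen. This gives~(i).

For~(iii), consider a cell $(t,a)$ that joins $A$ by one of the first three
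rules. Its \emph{trial} starts at that moment, from the gate that was marked.
The trial ends when the other gate is marked for $a$, or when the walk ends. It
\emph{succeeds} if it ends with a horizontal step onto the other gate, inside
segment $t$ and lane $L_{t,a}$. Otherwise it \emph{fails}. In particular, it
fails at once if both gates are marked together.

Let $X_{t,a}$ be the cost of two kinds of steps: horizontal steps inside segment
$t$ and lane $L_{t,a}$, and vertical steps strictly inside segment $t$ that lie
between two consecutive visits to $a$-nodes and are not part of a switch. These
steps are disjoint for different cells, and disjoint from all switches.

Fix all fields except $F_{t,a}$. By~(i), this determines whether the trial
starts, and from which gate. During the trial, the walker can reach the
$a$-nodes strictly inside the segment only through that gate, since a switch
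inside the segment ends the trial. We can therefore simulate the trial by a
walker for $F_{t,a}$. On its entry line, it follows the original walker for
free. Inside the segment, it repeats the steps counted in $X_{t,a}$, postponing
any vertical excursion out of the lane until the original walker has returned to
the lane. If the trial fails, it quits. Hardness of $F_{t,a}$ yields
\begin{equation}\label{eq:trial}
\E\big[X_{t,a}+2v_{t,a}\cdot\one[\text{the trial fails}]\big]\ \ge\
v_{t,a}\cdot\Pr[\text{the trial starts}].
\end{equation}

It remains to count the failures. Call a mark made by the first or third rule a
\emph{seed}. There are at most $2+4S$ seeds. Every other new mark made before
quitting is placed at the end of a successful trial. A seed starts at most two
trials, and a successful trial starts at most one. Hence at most $4+8S$ trials
fail, and the failure terms in~\eqref{eq:trial} sum to at most $8v^*+16v^*S$.
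The switches pay for $16v^*S$. Finally, the fourth rule adds at most $\tau$
cells, and the quitting price pays for those. Summing~\eqref{eq:trial} over all
cells gives~(iii).
\end{proof}

The last tool bounds what can be learned by reading a Gaussian vector in an
adaptively chosen order.

\begin{lemma}\label{lem:gauss}
Let $\chi\in\{-1,+1\}$ be uniform and let $\lambda=\nu_\chi+\mathbf Mg$. Here
$\nu_{\pm1}$ are fixed vectors, $\mathbf M$ is a fixed matrix with linearly
independent rows, and $g$ is a standard Gaussian vector independent of $\chi$.
An observer with independent randomness reads coordinates of $\lambda$
adaptively. Let $A$ be the final set of coordinates read, and let
\[
I(A)=\min\big\{\|z\|^2:\ \mathbf Mz\text{ agrees with }\nu_{+1}-\nu_{-1}
\text{ on }A\big\}.
\]
Then every output $a\in\{-1,+1\}$ of the observer satisfies
$\E[a\chi]\le\frac12\sqrt{\E[I(A)]}$.
\end{lemma}

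\begin{proof}
Write $\mu=\nu_{+1}-\nu_{-1}$ and $\Sigma=\mathbf M\mathbf M^{\top}$. By least
squares, $I(A)=\mu_A^\top\Sigma_{AA}^{-1}\mu_A$. Suppose that the observer has
read the set $U$ and next reads coordinate $i$. For either value of $\chi$, this
coordinate is conditionally Gaussian with variance
$s^2=\Sigma_{ii}-\Sigma_{iU}\Sigma_{UU}^{-1}\Sigma_{Ui}$. The two conditional
means differ by $d=\mu_i-\Sigma_{iU}\Sigma_{UU}^{-1}\mu_U$. The relative entropy
between these two laws is $d^2/(2s^2)$. By the Schur complement formula, this
equals $\frac12\big(I(U\cup\{i\})-I(U)\big)$.

By the chain rule, the two relative entropies between the laws of the observer's
transcript are $\frac12\E[I(A)\mid\chi=+1]$ and $\frac12\E[I(A)\mid\chi=-1]$.
One of them is at most $\frac12\E[I(A)]$. Pinsker's inequality then bounds the
total variation distance by $\frac12\sqrt{\E[I(A)]}$, and $\E[a\chi]$ is at most
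that distance.
\end{proof}

\subsection{The Recursion}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We use induction on $j$. The field $G_0(q)$ has length $1$, and all its tolls
are $c_0$. It is $c_0$-hard. For~(b), take one horizontal step and
$|q|\le f(q)$ vertical steps.

Now let $j\ge1$, and write $P=N^{j-1}$ and $c=c_0P$. A \emph{copy} of tilt $q'$
means an independent sample of $G_{j-1}(q')$. Copies are $c$-hard and have
period $P$.

\paragraph{The noise.}
Choose the \emph{good side} $\chi\in\{-1,+1\}$ uniformly at random. Let
$\sigma=1/(16b)$, and let all the variables $\xi_{i,r}$ and $\eta_{t,a}$ below
be independent centered Gaussians of variance $\sigma^2$. For $1\le t\le T$ and
$a\in\{-1,+1\}$, set
\[
W_t=\sum_{i=1}^{b}\xi_{i,\lceil t/2^i\rceil},\qquad
\lambda_{t,a}=1+\eps-2\eps a\chi+W_t+\eta_{t,a}.
\]
Thus $\xi_{i,r}$ is shared by both sides throughout an aligned block of $2^i$
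indices. Let $k_{t,a}$ be the integer in $[m/2,3m/2]$ closest to
$m\lambda_{t,a}$, and let $e_{t,a}=|k_{t,a}/m-\lambda_{t,a}|$.

The variable $W_t+\eta_{t,a}$ has variance at most $1/(128b)$, so its absolute
value exceeds $1/4$ with probability at most $2\exp(-4b)$. Outside this event,
$e_{t,a}\le1/m$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:clip}
\E[e_{t,a}]\le 1/m+2\exp(-2b)\le\eps^2 .
\end{equation}

\paragraph{The field.}
For $0\le u\le N$ and a side $a$, define
\[
z_a(u)=qu+a\big(T+\min\{u,\ N/4,\ N-u\}\big).
\]
The lane with \emph{center} $z$ and \emph{radius} $r$ consists of all rows
within distance $rP$ of the set $zP+NP\Z$. To \emph{truncate} a tilt means to
replace it by the nearest integer in $[-Q,Q]$. The field $G_j(q)$ is the
concatenation of three independent corridors.
\begin{itemize}
\item The \emph{opening} has one segment for each $u=0,\dots,N/4-1$. On side
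$a$, the lane has center $z_a(u)$ and radius $T/2$. The field is a single copy
whose tilt is $q+a$, truncated.
\item The \emph{middle} has segments $t=1,\dots,T$, each of length
$2m\ell_{j-1}$. On side $a$, the lane has center $z_a(N/4+(t-1)m)$ and radius
$N/16$. The field consists of $k_{t,a}$ copies of tilt $q$, followed by zero
tolls.
\item The \emph{closing} has one segment for each $u=3N/4,\dots,N-1$. On side
$a$, the lane has center $z_a(u)$ and radius $T/2$. The field is a single copy
whose tilt is $q-a$, truncated.
\end{itemize}
The total length is $(N/2+2mT)\ell_{j-1}=\ell_j$, and the period is $NP=N^j$.

We check the separation of opposite lanes in equal or adjacent segments of one
corridor. In the opening and the closing, their centers are at distance at least
$2T-Q$ modulo $N$. Hence the lanes are at distance at least
\[
(T-Q)P\ge TP/4=16c.
\]
In the middle, the centers are at distance at least $N/2-2T-Qm$ modulo $N$.
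Hence the lanes are at distance at least
\[
(3N/8-2T-Qm)P\ge 3NP/16=16\cdot\tfrac32mc.
\]

\paragraph{Property (a).}
Apply Lemma~\ref{lem:corridor} to the opening, with all values equal to $c$.
By~(ii), the set $A$ contains a cell of every segment. So the opening is
$(N/4-8)c$-hard, as the corresponding quitting price is at least $Nc/4$. The
same holds for the closing. We will show that the middle is $(1+\eps/4)Tmc$-hard.
Since $Tm=N/2$ and $\eps N/8\ge16$, Lemma~\ref{lem:concat} then shows that
$G_j(q)$ is $Nc$-hard, which is~(a).

Consider a deterministic walker in the middle, with quitting price
$2(1+\eps/4)Tmc$. Conditioned on $\chi$ and the noise, the fields of the cells
are independent. By Lemma~\ref{lem:concat}, the field of $(t,a)$ is
$k_{t,a}c$-hard. So Lemma~\ref{lem:corridor} applies with $v^*=\frac32mc$.

Let $(t,a_t)$ be the first cell of segment $t$ to join $A$, and let $D$ be the
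number of segments with both cells in $A$. Since every $k_{t,a}$ is at least
$m/2$, we get
\begin{equation}\label{eq:cost}
\frac{\E[\text{cost}]}{mc}\ \ge\
\sum_{t=1}^T\E\Big[\frac{k_{t,a_t}}m\Big]+\frac{\E[D]}2-12 .
\end{equation}
By~(i), the side $a_t$ is chosen independently of $\eta_{t,+1}$ and
$\eta_{t,-1}$. Hence $\E[\eta_{t,a_t}]=0$. Also $\E[W_t]=0$, and
\eqref{eq:clip} gives
\begin{equation}\label{eq:first}
\E[k_{t,a_t}/m]\ \ge\ 1+\eps-2\eps\,\E[a_t\chi]-2\eps^2 .
\end{equation}
If $\E[D]\ge4\eps T$, we use only $\E[a_t\chi]\le1$. The right-hand side
of~\eqref{eq:cost} is then at least $(1+\eps-2\eps^2)T-12$.

Suppose instead that $\E[D]<4\eps T$. Sample in advance $2m$ copies for each
cell, independently of $\lambda$, and use the first $k_{t,a}$ of them. By~(i),
the growth of $A$ is then an observer in the sense of Lemma~\ref{lem:gauss}. It
reads $\lambda_{t,a}$ when $(t,a)$ joins $A$, and the copies are its independent
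randomness. Changing $\chi$ from $-1$ to $+1$ shifts $\lambda_{t,a}$ by
$-4\eps a$. To bound $I(A)$, we reproduce this shift on $A$ by moving few noise
variables.

For a segment with both cells in $A$, we move its two variables $\eta_{t,a}$.
The other segments form at most $D+1$ intervals. By~(ii), all cells of $A$ in
one interval are on the same side $a$. An interval of length $s$ is a disjoint
union of at most $2b+s/B$ aligned dyadic blocks of size at most $B$. For each
block we move one variable by $-4\eps a$. This is $\eta_{t,a}$ if the block is
$\{t\}$, and the variable $\xi_{i,r}$ of the block otherwise. In total, we move
\[
J\le 2D+2b(D+1)+T/B
\]
variables, each by $4\eps$ in absolute value. Since $\eps=1/(bB)$, we have
$\E[J]\le10T/B$. Therefore
\[
\E[I(A)]\ \le\ \frac{16\eps^2}{\sigma^2}\cdot\frac{10T}{B}
\ =\ \frac{10\cdot2^{12}\,T}{B^3}\ <\ \frac14 .
\]
Lemma~\ref{lem:gauss} gives $\E[a_t\chi]\le1/4$ for every $t$.
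By~\eqref{eq:first}, the right-hand side of~\eqref{eq:cost} is at least
$(1+\eps/2-2\eps^2)T-12$.

In both cases the bound exceeds $(1+\eps/4)T$, because $\eps T\to\infty$ as
$b\to\infty$. This proves~(a).

\paragraph{Property (b).}
The walk stays on the good side. It crosses each copy along the walk given by
the induction hypothesis, translated vertically by a multiple of $P$.

It first moves from row $0$ to row $z_\chi(0)P=\chi TP$. In the opening and the
closing, it enters segment $u$ in row $z_\chi(u)P$. It remains in the lane,
since $Q+1\le T/2$. It leaves the copy in row $z_\chi(u+1)P$, unless the tilt
was truncated. In that case it makes $P$ extra vertical steps to reach this row.
After the closing, it makes $TP$ vertical steps from row $z_\chi(N)P$ to row
$qNP$.

In the middle, every copy displaces the walk by $qP$ rows, and the number of
copies is random. Let $Y_t=\sum_{s\le t}(k_{s,\chi}-m)$. Without corrections,
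the walk would leave segment $t$ in row $\big(z_\chi(N/4+tm)+qY_t\big)P$. Let
$\mathcal E$ be the event that $Q|Y_t|\le N/32$ for all $t$.
\begin{itemize}
\item If $\mathcal E$ holds, the walk makes a single correction, of at most
$Q|Y_T|P$ steps, at the end of the middle.
\item Otherwise, it returns to row $z_\chi(N/4+tm)P$ after each segment $t$.
This takes at most $T\cdot QmP/2=QNP/4$ steps in total.
\end{itemize}
In both cases it stays within $(N/32+2mQ)P\le NP/16$ rows of the center of the
current lane, so it remains in the lane. The entire walk stays in the rows
$|y|\le(Q+1)NP$.

To estimate the corrections, let $Z_t=\sum_{s\le t}(W_s+\eta_{s,\chi})$. This is
a centered Gaussian variable of variance at most
\[
\sigma^2\sum_{i=0}^b\frac{T}{2^i}\cdot4^i\ \le\ 2\sigma^2BT\ =\ 2^{11}(\eps T)^2 .
\]
Moreover,
\[
|Y_t|/m\ \le\ \eps T+|Z_t|+\sum_{s\le T}e_{s,\chi}.
\]
Together with~\eqref{eq:clip}, whose proof also applies to $e_{s,\chi}$, this
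gives $\E|Y_T|\le48\eps Tm=24\eps N$.

If $\mathcal E$ fails, then for some $t$ one of the three terms on the right
exceeds $T/(48Q)$. The first term never does. The second does with probability
at most $2T\exp(-\Omega(1/\eps))\le\eps/2$, by the Gaussian tail bound and a
union bound. The third does with probability at most $48Q\eps^2\le\eps/2$, by
Markov's inequality. So the corrections take at most $25\eps QNP$ steps in
expectation. The first and last vertical moves add $2TP\le\eps QNP$ steps.

The expected number of copies crossed in the middle is at most
$(1-\eps+\eps^2)Tm\le(1-\eps/2)N/2$, and the copies are independent of this
number. Overall, the walk crosses at most $(1-\eps/4)N$ copies in expectation.
This proves the bound on its tolls.

Finally, we count vertical steps. A segment of the opening or closing whose tilt
before truncation is $q\pm1$ takes at most $f(q\pm1)P$ of them in expectation.
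This remains true after truncation, since $f(Q)+1\le f(Q+1)$. The opening and
the closing use opposite signs. Hence the expected number of vertical steps,
divided by $NP$, is at most
\begin{align*}
\frac{f(q+1)+f(q-1)}4+\Big(1-\frac\eps2\Big)\frac{f(q)}2+26\eps Q
&= f(q)+\frac1{2Q}-\frac\eps4f(q)+26\eps Q\\
&\le f(q).
\end{align*}
The last step uses $1/Q\le\eps Q$ and $f(q)\ge108Q$.
\end{proof}

\subsection{From Fields to Scenes}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h=\lceil(4/\eps)\ln T\rceil$ and $F=G_h(0)$. By Lemma~\ref{lem:main}, the
field $F$ is $C$-hard for $C=TN^h/64$. It also contains a walk $\gamma$ of
expected cost at most
\[
C/T+108QN^h\ \le\ 109QN^h .
\]
Set $M=2C$ and $R=(Q+2)N^h+C$. The numbers $\ell_h$, $M$ and $R$ are all at most
$2^{O(hb)}=2^{O(b^32^b)}$. Given a large $n$, we choose $b$ so that
$b^32^b=\Theta(\log n)$, with a small enough constant to ensure
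$100\,RM\ell_h\le n$. In particular, $b=\Theta(\log\log n)$.

\paragraph{The scene.}
We measure heights in units of $H=n$. Starting at $x=0$, we lay out $\ell_h$
vertical \emph{columns}. Each consists of $2M+4$ vertical \emph{slots} of width
$3$, numbered from $1$ within the column. The rest of the plane is empty. In
slot $i$ of column $x$, with $p=i\bmod2$, we place the following obstacles.
\begin{itemize}
\item For $-R-1\le y\le R$, a \emph{guard} spans the full width of the slot,
between heights $10y+3+p$ and $10y+6+p$.
\item For $|y|\le R$, two \emph{panels} of row $y$ occupy the middle third of
the slot. Together they fill the heights from $10y-4+p$ to $10y+3+p$, between
two guards. They meet at height $10y+d$, which we call the \emph{door}. Here
$d=1$ if $i\in\{3,5,\dots,2\min\{F(x,y),M\}+1\}$, and $d=0$ otherwise.
\end{itemize}
All obstacles have sides of length at least $1$. Only the doors depend on $F$,
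and the doors of the first two and last two slots of each column do not.

A route can follow $\gamma$. It makes vertical steps along the boundaries
between columns, at length $10H$ each. It crosses a column through the doors of
one row, with vertical travel $2H$ times the toll. Hence the expected length of
a shortest route is at most
\begin{equation}\label{eq:opt}
n+10H\cdot109QN^h\ \le\ 1100\,HQN^h .
\end{equation}

We record one property of the scene. Within the heights covered by the obstacles,
the center line of a slot is free only at the doors and at the horizontal sides
of the guards. Modulo $10$, these heights are $d,4,7$ in an odd slot, and
$0,3,6$ in an even slot. Therefore:
\begin{itemize}
\item[($*$)] Free points on the center lines of two adjacent slots differ in
height by at least $H$, unless both are doors at the same height $10y$.
\end{itemize}

\paragraph{Turning a robot into a walker.}
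Fix a deterministic robot that reaches the wall, and let $V$ be its total
vertical travel. The \emph{zone} of row $y$ consists of the heights in
$[10y-4,10y+4]$, and it contains all panels of that row. The \emph{current row}
is the row whose zone the robot visited last. It changes by $1$ at a time, and
at most $V/(2H)$ times.

The walker stays in the current row, on the line that corresponds to the column
boundary that the robot visited last. It quits if the current row reaches
$\pm R$. In that event $V\ge2CH$.

Suppose that the robot reaches a new column boundary, having crossed column $x$.
Let $K$ be the interval of rows that were current during this crossing, and let
$\theta=\min_{y\in K}F(x,y)$. For each $i=1,\dots,\min\{\theta,M\}$, the robot
has passed between the center lines of slots $2i+1$ and $2i+2$. No row of $K$
has its door at height $10y$ in slot $2i+1$. By~($*$), the vertical travel
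during the crossing is at least $H\min\{\theta,M\}$.

If $\theta=\infty$, the walker quits and pays $2C=M$. Otherwise it moves to the
cheapest row of $K$, pays the toll $\theta$, and returns to the current row.
This takes at most $2(|K|-1)$ additional vertical steps. Altogether, the walker
pays at most
\[
3\cdot\frac V{2H}+\frac VH+\frac VH\ \le\ \frac{4V}H .
\]
The three terms account for its vertical steps, for crossing or quitting at a
column, and for quitting at row $\pm R$.

We must check that the walker knows everything that the robot sees. Inside the
columns, the band between two zones is covered by guards. A line of sight can
cross it only along a vertical boundary between slots, and such a boundary meets
no panel. A line of sight that passes through the middle third of a slot is
horizontal. By~($*$), it passes through two of them only if it is at a height
$10y$.

So, apart from looking along such a height, the robot sees only panels of the
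current row that are at most two slots away. From the left of the columns, it
sees only panels of the first two slots. These panels either do not depend on
$F$, or are determined by a toll incident to the walker's node. Along height
$10y$, the robot sees through columns of toll $0$ in the current row, and into
the first column of positive toll. The walker learns the same at no cost, by
walking along its row and back.

\paragraph{The ratio.}
Since $F$ is $C$-hard, every deterministic robot satisfies
\[
\E[V]\ \ge\ CH/4\ =\ HTN^h/256 .
\]
By averaging, so does every randomized robot. Comparing with~\eqref{eq:opt},
some outcome of $F$ gives a scene in which its ratio is at least
\[
\Omega\Big(\frac TQ\Big)=\Omega\Big(\frac{2^{5b/2}}{\sqrt b}\Big)
=\Omega\Big(\frac{\log^{5/2}n}{b^{8}}\Big)
=\Omega\Big(\frac{\log^{5/2}n}{(\log\log n)^{8}}\Big).\qedhere
\]
\end{proof}

The proof works for every $H\ge n$. The theorem therefore remains true if the
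definition of competitiveness allows an additive term that depends on $n$.

\begin{proof}[Proof of Corollary~\ref{cor:point}]
The walk $\gamma$ has tilt $0$, so it ends in row $0$. Hence the route
in~\eqref{eq:opt} ends at the point $(n,0)$. A robot that reaches this point has
reached the wall, so the lower bound on its travel is unchanged. The scene has
at most $3(2R+2)(2M+4)\ell_h\le n$ obstacles, by the choice of $b$.
\end{proof}

\section{Conclusions}

We have shown that randomized navigation among axis-parallel rectangles has
competitive ratio at least $\log^{5/2-o(1)}n$. This exceeds the ratio of every
metrical task system with polynomially many states. The excess comes from the
fact that the robot has to pay in order to observe the routes that it does not
follow.

The exponent $5/2$ is the difference of two terms. The exponent $3$ reflects how
long a small discount can be hidden from a learner who pays for switching. The
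exponent $1/2$ comes from adding slopes with random signs. We do not know
whether the result is tight, and we have not tried to optimize the power of
$\log\log n$. Determining the exact order of the randomized competitive ratio
remains open.

\end{document}
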